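\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{problem}{Open Problem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\her}{her}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Normal subgroups of automorphism groups\\ of simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
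\noindent We find all normal subgroups of the automorphism groups of
UHF algebras and of the Jiang--Su algebra: in each case there are
exactly four. More generally, we show that the outer automorphism
group of every unital, separable, simple, nuclear, $\cZ$-stable
$C^*$-algebra with a trace has a least non-trivial normal subgroup.
\end{abstract}

\section{Introduction and main results}

\subsection{The main phenomenon}

An automorphism of a $C^*$-algebra $A$ with a unique tracial state
$\tau$ is called {\it weakly inner} if its extension to the factor
$\pi_\tau(A)''$ is inner. The classes of such automorphisms form a
normal subgroup $W(A)$ of $\Out(A)=\Aut(A)/\Inn(A)$.

\medskip
\noindent{\bf Convention: Throughout, $A$ is a unital, separable,
simple, nuclear, infinite-dimensional $C^*$-algebra with at least one
trace (that is, tracial state). Normal subgroups are not assumed to be
closed.}

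\medskip
If the trace is unique, then $\pi_\tau(A)''$ is the hyperfinite
$\mathrm{II}_1$ factor $\cR$ \cite{C2}. The point of this paper is that
for the basic stably finite algebras {\it weak innerness is the only
obstruction to simplicity of $\Out(A)$.} We prove this for all UHF
algebras, in particular for the CAR algebra, and for the Jiang--Su
algebra $\cZ$.

\subsection{Setting the stage}

\subsubsection{Closed subgroups and inner automorphisms}

In the point-norm topology, the closure of the group of automorphisms
$\Ad u$, with $u$ connected to $1$, is topologically simple. This was
proved by Elliott and R\o rdam \cite{ER} for a class containing the UHF
algebras, by Ng and Ruiz \cite{NRu} for a class containing $\cZ$, and
by Robert \cite{Rob} for all simple $C^*$-algebras. The abstract
structure of the unitary group is also well understood
\cite{HS,NR,CR}. These results leave open what happens between
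$\Inn(A)$ and its closure, which for UHF algebras and for $\cZ$ is the
whole of $\Aut(A)$.

\subsubsection{Outer automorphisms}

Connes \cite{C1} proved that $\Out(\cR)$ is a simple group. The same
question for the Cuntz algebra $\cO_2$ was answered very recently:
according to \cite{O}, the outer automorphism group of a unital
Kirchberg algebra is simple whenever every automorphism has the
$KK$-class of the identity. (The normal subgroups of $\Aut(\cO_n)$ are
also studied in \cite{Ai}.) In the presence of a trace the answer has
to be different, as the following classical example shows.

\begin{example}
Write the CAR algebra as $\bigotimes_n M_{4^n}$ and put
$w_n=\mathrm{diag}(-1,1,\dots,1)\in M_{4^n}$. The product
$w_1w_2\cdots$ converges in the trace norm, so $\bigotimes_n\Ad w_n$ is
weakly inner. It is not inner, since it acts non-trivially on central
sequences.
\end{example}

Such automorphisms have no Rokhlin property, so the usual uniqueness
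theorems up to cocycle conjugacy do not apply to them. As far as we
know, the normal subgroups of $\Out(A)$ have not been determined before
for any algebra satisfying our convention.

\subsection{Normal subgroups of automorphism groups}

\subsubsection{UHF algebras and the Jiang--Su algebra}

\begin{thm}[Main Theorem]\label{thm-main}
Let $A$ be a UHF algebra or the algebra $\cZ$.
\begin{itemize}
\item[(i)] The group $\Out(A)$ has exactly three normal subgroups:
$1$, $W(A)$ and $\Out(A)$.
\item[(ii)] The group $W(A)$ is uniformly simple: for every
$\beta\neq1$ in $W(A)$, each element of $W(A)$ is a product of eight
conjugates of $\beta^{\pm1}$ by elements of $W(A)$.
\item[(iii)] The quotient $\Out(A)/W(A)$ is isomorphic to $\Out(\cR)$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor-aut}
For the same algebras, $\Aut(A)$ has exactly four normal subgroups: the
trivial group, the inner automorphisms, the weakly inner automorphisms
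and the whole group. The three successive quotients are simple.
\end{cor}

\subsubsection{General algebras}

The two ends of this picture persist in much greater generality. Recall
that $A$ is {\it $\cZ$-stable} if $A\cong A\otimes\cZ$. The next
theorem places no restriction on the $K$-theory or on the trace
simplex, and does not assume the universal coefficient theorem.

\begin{thm}\label{thm-least}
If $A$ is $\cZ$-stable, then $\Out(A)$ has a least non-trivial normal
subgroup $K(A)$. For every $\beta\ne1$ in $\Out(A)$, each element of
$K(A)$ is a product of eight conjugates of $\beta^{\pm1}$.
\end{thm}

\noindent The subgroup $K(A)$ is described in Definition
\ref{def-thin}.

\begin{thm}\label{thm-onto}
If $A$ has a unique trace, then the approximately inner automorphisms
of $A$ map onto $\Out(\cR)$.
\end{thm}

For AF algebras we can also fill in the middle. Write $\Lambda(A)$ for
the group of automorphisms of the ordered group $K_0(A)$ which fix
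$[1]$.

\begin{thm}\label{thm-af}
If $A$ is an AF algebra with a unique trace, then $K(A)$ is simple and
$$\Out(A)/K(A)\cong\Out(\cR)\times\Lambda(A).$$
Hence the non-trivial normal subgroups of $\Out(A)$ are the preimages
of $1\times N$ and of $\Out(\cR)\times N$, where $N$ is normal in
$\Lambda(A)$.
\end{thm}

\begin{problem}
Determine $\Out(A)/K(A)$ for an arbitrary $\cZ$-stable algebra $A$.
\end{problem}

\medskip
\noindent{\sc Organization of the paper:} Section \ref{sec-alg}
develops a calculus of infinite products in $\Out(A)$ and recalls two
commutator identities. In Section \ref{sec-least} we prove that every
outer automorphism normally generates a group containing $K(A)$; this
is the main part of the paper. Theorem \ref{thm-onto} is proved in
Section \ref{sec-lift}. In Section \ref{sec-log} we identify $K(A)$ for
AF algebras and for $\cZ$, and in Section \ref{sec-end} we put the
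pieces together.

\section{Algebraic tools: infinite products and displacement}
\label{sec-alg}

We reserve the notation $[x,y]$ for $xyx^{-1}y^{-1}$. Two elements
{\it $\eps$-commute} if $\|xy-yx\|\le\eps$. For $p\ge0$ put
$\her(p)=\overline{pAp}$.

We use the following properties of $\cZ$ from \cite{JS}. It has a
unique trace, it is isomorphic to $\cZ\otimes\cZ$ and to
$\cZ^{\otimes\infty}$, all its automorphisms are approximately inner,
and AF algebras satisfying our convention are $\cZ$-stable. Further,
$\cZ$ contains a positive element $\zeta$ whose spectral measure is
Lebesgue measure on $[0,1]$, see \cite[Theorem 2.1]{Ro}.

\subsection{Thin automorphisms}

Fix a dense sequence $(a_j)_{j\geq 1}$ in the set of self-adjoint
contractions of $A$, and put
$$c(z)=\sum_j2^{-j}\|za_j-a_jz\|,\qquad
\|z\|_2=\sup_\tau\tau(z^*z)^{1/2},\qquad \rho(z)=c(z)+\|z\|_2,$$
where $\tau$ runs over all traces. A bounded sequence $(z_n)$ is
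{\it central} if $c(z_n)\to0$; equivalently, it asymptotically commutes
with every element of $A$. The function $\rho$ is a $*$-invariant
seminorm with $\rho(z)\le3\|z\|$. For unitaries $u,v$ and self-adjoint
$h$ we have
\begin{gather*}
\rho(uv-1)\le\rho(u-1)+\rho(v-1),\qquad \rho(e^{ih}-1)\le\rho(h),\\
\rho(uzu^*)\le\rho(z)+2\rho(u-1)\|z\|.
\end{gather*}
Convergence of automorphisms of $A$ is always pointwise in norm. If
$\alpha_n\to\alpha$ in $\Aut(A)$, then $\alpha_n^{-1}\to\alpha^{-1}$.
Consequently, for a bounded sequence $(z_n)$,
\begin{equation}\label{eq-inv}
\rho(z_n)\to0\quad\Longrightarrow\quad\rho(\alpha_n(z_n))\to0.
\end{equation}

\begin{defin}\label{def-thin}
A unitary is {\it $(L,\delta)$-small} if it lies within distance
$\delta$ of a product $e^{ih_1}\cdots e^{ih_L}$, where the $h_j$ are
self-adjoint contractions with $\rho(h_j)\le\delta$. An automorphism
$\alpha$ is {\it thin} if there exist $L\in\N$ and unitaries $u_n$ such
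that $\Ad u_n\to\alpha$ and, for every $\delta>0$, the unitary
$u_k^*u_l$ is $(L,\delta)$-small for all sufficiently large $k,l$. We
write $K(A)\subset\Out(A)$ for the set of classes of thin
automorphisms.
\end{defin}

Inner automorphisms are thin. It follows from \eqref{eq-inv} and the
identities
$$(u_kv_k)^*(u_lv_l)=\Ad v_k^*(u_k^*u_l)\cdot v_k^*v_l,\qquad
u_ku_l^*=\Ad u_k(u_l^*u_k)$$
that $K(A)$ is a normal subgroup of $\Out(A)$. In the definition,
$(u_n)$ is a Cauchy sequence for $\|\cdot\|_2$. Hence
$K(A)\subset W(A)$ when the trace is unique.

\subsection{Sparse products}

A sequence $(S_n)$ of finite sets of unitaries is {\it sparse} if every
element of $S_n$ $4^{-n}$-commutes with $a_1,\dots,a_n$ and with all
elements of $S_1\cup\dots\cup S_{n-1}$. Let $\Gamma$ be the group of
sequences $z=(z_n)$ in which $z_n$ is a word in $S_n^{\pm1}$ whose
length is bounded independently of $n$.

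\begin{lemma}\label{lem-prod}
For $z\in\Gamma$ the limit $\Pi(z)=\lim\Ad(z_1\cdots z_n)$ exists in
$\Aut(A)$. The induced map $\Gamma\to\Out(A)$ is a homomorphism, and it
is trivial on sequences with $\sum\|z_n-1\|<\infty$. If the trace is
unique and $\sum\|z_n-1\|_2<\infty$, then $\Pi(z)$ is weakly inner.
\end{lemma}

\begin{proof}
Put $P_n=z_1\cdots z_n$. For fixed $j$, the element $z_n$ commutes up
to $O(n4^{-n})$ with $a_j$ and with $P_{n-1}$, and hence with
$P_{n-1}^*a_jP_{n-1}$. Therefore $\Ad P_n$ and $\Ad P_n^*$ both
converge, and their limits are mutually inverse.

Let $Q_n$ and $R_n$ be the partial products of $z'\in\Gamma$ and of
$zz'$, and put $T_n=P_nQ_nR_n^*$. Then
$$\|T_n-T_{n-1}\|=\|z_nQ_{n-1}-Q_{n-1}z_n\|=O(n4^{-n}).$$
So $T_n$ tends to a unitary $T$, and
$\Pi(z)\Pi(z')=\Ad T\circ\Pi(zz')$. Under the two summability
conditions, $P_n$ converges in $A$ and in $\cR$ respectively.
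\end{proof}

\subsection{Cutting into two products}\label{sec-cut}

Let $(u_n)$ be a sequence of unitaries. Given indices $n_1<n_2<\cdots$,
put $v_i=u_{n_i}^*u_{n_{i+1}}$ and define the {\it blocks}
$$z_i=\begin{cases}v_i&\text{if $i=1$ or $i$ is even},\\
\Ad(v_2v_4\cdots v_{i-1})(v_i)&\text{if $i\ge3$ is odd}.\end{cases}$$
An induction on $i$ gives
\begin{equation}\label{eq-cut}
u_{n_{2i+2}}=u_{n_1}\,(z_1z_3\cdots z_{2i+1})\,(z_2z_4\cdots z_{2i}).
\end{equation}
We shall choose the indices one at a time. Suppose that
$n_1,\dots,n_{i-1}$ are fixed. Then $z_1,\dots,z_{i-2}$ are fixed too.
With $k=n_i$ and $l=n_{i+1}$, the block $z_i$ has the form
\begin{equation}\label{eq-block}
u_k^*u_l\qquad\text{or}\qquad\Ad(tu_k)(u_k^*u_l),
\end{equation}
where the unitary $t=v_2v_4\cdots v_{i-3}u_{n_{i-1}}^*$ does not depend
on $k$ and $l$.

\subsection{Displacement}

The next two identities are taken from Burago, Ivanov and Polterovich
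\cite[Section 2]{BIP}. The first is older, see \cite{An,EP}.

\begin{lemma}\label{lem-four}
If $X,Y,\beta$ are elements of a group and $\beta Y\beta^{-1}$ commutes
with $X$, then $[Y,X]$ is a product of four conjugates of
$\beta^{\pm1}$ by words in $X,Y$.
\end{lemma}

\begin{proof}
We have $[Y,X]=[Y\beta Y^{-1}\beta^{-1},X]$.
\end{proof}

\begin{lemma}\label{lem-spread}
Let $p\ge0$, and let $x$ be a unitary such that the elements
$x^ipx^{-i}$, $0\le i\le m$, are pairwise orthogonal. Let
$y_0,\dots,y_m$ be unitaries in $1+\her(p)$ with $y_m=1$. Then
$y=\prod_{i=0}^{m-1}x^iy_ix^{-i}$ satisfies
$$\|[y,x]-y_0\|\le\max_i\|y_i-y_{i-1}\|.$$
\end{lemma}

\begin{proof}
The algebras $x^i\her(p)x^{-i}$ are pairwise orthogonal. Hence
$$[y,x]=y_0\prod_{i=1}^mx^i(y_iy_{i-1}^{-1})x^{-i},$$
and the distance from the last product to $1$ is the largest of the
distances from its factors to $1$.
\end{proof}

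Elements $x,p$ as above will come from $\cZ$.

\begin{lemma}\label{lem-ztower}
For $m\in\N$ and $\eps>0$ there exist in $\cZ$ a positive element $q$
of norm one and a self-adjoint $H$ with $\|H\|\le\pi$ and
$\|H\|_2\le\eps$, such that the elements $e^{ijH}qe^{-ijH}$,
$0\le j\le m$, are pairwise orthogonal.
\end{lemma}

\begin{proof}
On $\her((\zeta-1+\eta)_+)$ we have
$\|\cdot\|_2\le\eta^{1/2}\|\cdot\|$. This algebra is simple and not of
type I. By Glimm's lemma (see \cite[Proposition 4.10]{KR1}) it receives
a non-zero $*$-homomorphism $\psi$ from $C_0((0,1])\otimes M_{m+1}$.
Rescaling the interval, we may assume that $1$ lies in the support of
$\psi$. Fix continuous functions $f_1,f_2\colon[0,1]\to[0,1]$ with
\begin{equation}\label{eq-f}
f_1|_{[0,1/3]}=0,\quad f_1|_{[1/2,1]}=1,\quad f_2|_{[0,1/2]}=0,\quad
f_2(1)=1.
\end{equation}
Write the cyclic permutation matrix as $e^{iH_0}$ with $\|H_0\|\le\pi$.
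For small $\eta$, the elements $H=\psi(f_1\otimes H_0)$ and
$q=\psi(f_2\otimes e_{11})$ are as required.
\end{proof}

\section{Analytic arguments}

\subsection{The normal closure of an outer automorphism}
\label{sec-least}

In this subsection $A$ is $\cZ$-stable.

\begin{lemma}[Fundamental Lemma]\label{lem-fund}
Let $\beta$ be an outer automorphism, $L\in\N$ and $\eps>0$. There is
$\delta>0$ such that for every $(L,\delta)$-small unitary $v$ one can
find unitaries $g,x,y$ with the following properties:
\begin{itemize}
\item[(a)] $\rho(w-1)\le\eps$ for $w=v,g,x,y$;
\item[(b)] $\|gvg^*-[y,x]\|\le\eps$;
\item[(c)] $\beta(y)$ and $x$ $\eps$-commute.
\end{itemize}
\end{lemma}

\noindent We postpone the proof and first draw the conclusion we need.

\begin{prop}\label{prop-eight}
Let $\beta\ne1$ in $\Out(A)$. Each element of $K(A)$ is a product of
eight conjugates of $\beta^{\pm1}$. The conjugating elements can be
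taken approximately inner and, if the trace is unique, also weakly
inner.
\end{prop}

\begin{proof}
Fix a representative of $\beta$. Let $\alpha$ be thin, with $L$ and
$(u_n)$ as in Definition \ref{def-thin}. We choose indices $n_i$ as in
Section \ref{sec-cut} and numbers $\eps_i\le2^{-i}$, so that the
Fundamental Lemma applies to the block $z_i$ with $\eps=\eps_i$. It
then provides a set
$$S_i=\{z_i,g_i,x_i,y_i,\beta(y_i)\}.$$

Suppose that $n_1,\dots,n_{i-1}$ and $S_1,\dots,S_{i-2}$ are known.
Take $\eps_i$ so small that for every unitary $w$ with
$\rho(w-1)\le\eps_i$, both $w$ and $\beta(w)$ $4^{-i}$-commute with
$a_1,\dots,a_i$ and with $S_1\cup\dots\cup S_{i-2}$. Let $\delta_i$
correspond to $\eps_i$ in the Fundamental Lemma. By \eqref{eq-block}
and \eqref{eq-inv}, we can take $n_i$ so large that $z_i$ is
$(L,\delta_i)$-small for {\it every} choice of $n_{i+1}>n_i$. The
choice of $n_i$ determines $z_{i-1}$, so we can select $S_{i-1}$ and
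continue.

The sequences $S_1,S_3,\dots$ and $S_2,S_4,\dots$ are both sparse. By
\eqref{eq-cut},
$$\alpha=\Ad u_{n_1}\circ\Pi(z_1,z_3,\dots)\circ\Pi(z_2,z_4,\dots).$$
Fix a parity, and let $Z,G,X,Y\in\Out(A)$ be the classes of the
infinite products of the $z_i,g_i,x_i,y_i$ of that parity. The product
of the $\beta(y_i)$ has class $\beta Y\beta^{-1}$. The errors in (b)
and (c) are summable, so Lemma \ref{lem-prod} turns them into exact
relations:
$$GZG^{-1}=[Y,X],\qquad[\beta Y\beta^{-1},X]=1.$$
By Lemma \ref{lem-four}, $Z$ is a product of four conjugates of
$\beta^{\pm1}$ by words in $G,X,Y$. These three classes are
approximately inner. If the trace is unique, they are weakly inner by
(a) and Lemma \ref{lem-prod}.
\end{proof}

\medskip
\noindent{\bf Proof of Lemma \ref{lem-fund}:} We first find a small,
almost central hereditary subalgebra which $\beta$ moves off itself.
Then we conjugate $v$ into it and apply Lemma \ref{lem-spread}.

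\medskip
\noindent{\sc Step 1:} {\it There is a central sequence $(e_n)$ of
positive elements of norm one with $\|\beta(e_n)e_n\|\to0$.}

By Kishimoto's theorem \cite[Theorem 2.1]{K}, for an outer automorphism
$\beta$ of a separable simple unital $C^*$-algebra there is a pure
state $\varphi$ disjoint from $\varphi\circ\beta$. Thus some central
self-adjoint unitary of $A^{**}$ has value $1$ at $\varphi$ and $-1$ at
$\varphi\circ\beta$. Approximate it in the weak$^*$ topology by
self-adjoint contractions from $A$. Their additive commutators with
elements of $A$ tend to zero weakly. Passing to convex combinations, we
get a central sequence of self-adjoint contractions $d_n$ with
$\varphi(d_n)\to1$ and $\varphi(\beta(d_n))\to-1$.

Let $d_n^\pm$ be the positive and negative parts of $d_n$, and put
$b_n=\frac12(d_n^++\beta(d_n^-))$. This is a central sequence of
positive contractions with $\|b_n\|\to1$. Let
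$e_n=(b_n/\|b_n\|)^{k_n}$, where $k_n\to\infty$ so slowly that $(e_n)$
is central. Then $\|(1-b_n)e_n\|\to0$. Both $1-d_n^+$ and
$1-\beta(d_n^-)$ are at most $2(1-b_n)$, so
$$\|e_n-e_nd_n^+\|\to0,\qquad\|e_n-\beta(d_n^-)e_n\|\to0.$$
Hence $\beta(e_n)e_n$ is asymptotic to
$\beta(e_n)\beta(d_n^+d_n^-)e_n=0$.

\medskip
\noindent{\sc Step 2:} {\it For $m\in\N$ and $\eps'>0$ there exist a
hereditary subalgebra $B\subset A$, a unitary $x\in1+B$ and a positive
$p\in B$ of norm one such that $\rho(x-1)\le\eps'$, $c(p)\le\eps'$, the
elements $x^ipx^{-i}$, $0\le i\le m$, are pairwise orthogonal, and}
\begin{equation}\label{eq-disp}
\|\beta(z)z'\|\le\eps'\|z\|\,\|z'\|\qquad(z,z'\in B).
\end{equation}

Identify $A$ with $A\otimes\cZ^{\otimes\infty}$. Take $e=e_n$ from
Step 1 with $n$ large. After a small perturbation, $e$ lies in a finite
tensor product. Take $H,q$ from Lemma \ref{lem-ztower}, with $\|H\|_2$
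small, in a tensor factor $\cZ$ much further out. With $f_1,f_2$ as in
\eqref{eq-f}, put
$$B=\her(f_1(e)),\qquad x=\exp(if_1(e)H),\qquad p=f_2(e)q.$$
Since $xf_2(e)=f_2(e)e^{iH}$, the conjugates of $p$ are orthogonal as
required. The numbers $c(f_1(e))$, $c(f_2(e))$, $c(H)$, $c(q)$ and
$\|H\|_2$ can be made as small as we wish, which gives the estimates
for $x$ and $p$. Finally, on $B$ the element $e\chi(e)$ acts as a unit,
where $\chi(t)=1/\max(t,1/3)$. So \eqref{eq-disp} holds as soon as
$9\|\beta(e)e\|\le\eps'$.

\medskip
\noindent{\sc Step 3:} {\it For $\eps'>0$ there is $\delta_0>0$ with
the following property. For every positive $p$ of norm one with
$c(p)\le\delta_0$ there is $\delta>0$ such that, for any self-adjoint
contractions $h_1,\dots,h_L$ with $\rho(h_j)\le\delta$, some unitary
$g$ satisfies}
\begin{equation}\label{eq-move}
\rho(g-1)\le\eps',\qquad\|(1-p)gh_j\|\le\eps'\quad(j=1,\dots,L).
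\end{equation}

The argument is adapted from the proof of property (SI) by Matui and
Sato \cite{MS}. The difference is that our $p$ is not tracially large.

\smallskip
{\it Choice of $\delta_0$.} Let $0<\eta<1$. Below, $O(\sqrt\eta)$
involves absolute constants only. Take $j_0$ with $2^{-j_0}\le\eta$ and
put $F=\{1\}\cup\{a_j,a_j^2:j\le j_0\}$. Fix a pure state $\varphi$. By
\cite[Lemma 3.1]{MS}, which is where nuclearity enters, there exist
$N\in\N$ and $d_i,t_{l,i}\in A$, $1\le i,l\le N$, such that
\begin{equation}\label{eq-nuc}
\Big\|\sum_{l,i,j}\varphi(d_i^*ad_j)\,t_{l,i}^*t_{l,j}-a\Big\|\le\eta
\qquad(a\in F).
\end{equation}
Let $\gamma>0$ be small, depending only on $\eta$ and on these
elements. Pure states can be excised \cite{AAP}: there is a positive
$f$ of norm one with $\|fzf-\varphi(z)f^2\|\le\gamma$ for all
$z=d_i^*ad_j$, $a\in F$. Choose $\delta_0$ so that every positive $p$
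of norm one with $c(p)\le\delta_0$ $\gamma$-commutes with all $d_i$ and
satisfies
$$\|(f+p)/2\|\ge1-\gamma^2.$$
To see that the last condition can be met, consider
$A_\infty=\ell^\infty(A)/c_0(A)$. A central sequence of positive
elements of norm one gives an element $\bar p\in A_\infty\cap A'$. The
quotient of $C^*(A,\bar p)$ by the ideal generated by the
non-invertible central element $1-\bar p$ is non-zero. It contains $A$
isometrically, because $A$ is simple. Hence $\|f+\bar p\|=2$.

Fix $p$ with $c(p)\le\delta_0$, and let $b$ be the element
$((f+p)/2-1+2\gamma^2)_+$, normalized to have norm one. For
$r\in\overline{bA}$ we have $r^*(2-f-p)r\le4\gamma^2r^*r$, and
therefore
\begin{equation}\label{eq-under}
\|(1-f)r\|\le2\gamma\|r\|,\qquad\|(1-p)r\|\le2\gamma\|r\|.
\end{equation}
By simplicity, $\kappa=\min_\tau\tau(b)$ is positive.

\smallskip
{\it Comparison.} Suppose that no $\delta$ works. Let $J$ be the ideal
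of $A_\infty$ formed by the sequences with $\|z_n\|_2\to0$. A sequence
of counterexamples gives self-adjoint contractions
$h_1,\dots,h_L\in J\cap A'$. There are positive contractions
$e,e'\in J\cap A'$ with $eh_j=h_j$ and $e'e=e$. Indeed, take
$e_n=\min(k_n\sum_jh_{j,n}^2,1)$ with $k_n\to\infty$ slowly enough, and
obtain $e'_n$ from $e_n$ in the same way. Write
$d_\tau(z)=\lim_k\tau(z^{1/k})$. Replacing $e_n$ by
$(e_n-\|e_n\|_2^{1/2})_+$, we may assume that
$\sup_\tau d_\tau(e_n)\to0$.

Put $b_n=b^{1/2}(1-e_n')b^{1/2}$ and $b_n'=(b_n-\kappa/2)_+$. For large
$n$ and all $\tau$ we have
$$N d_\tau(e_n)<\kappa/4\le d_\tau(b_n').$$
The algebra $A$ has strict comparison \cite[Corollary 4.6]{Ro}: such
inequalities imply that $e_n\otimes1_N$ is Cuntz subequivalent to
$b_n'$. So there are $r_{1,n},\dots,r_{N,n}\in(b_n')^{1/2}A$ such that,
in $A_\infty$,
$$r_l^*r_l=e,\qquad r_l^*r_{l'}=0\quad(l\ne l').$$
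In particular $r_l\in J$, and $r_l$ satisfies \eqref{eq-under}.
Moreover, $r_{l,n}$ is $b_n$ times an element of norm at most
$2\|r_{l,n}\|/\kappa$. Since $e$ commutes with $b$ and $e(1-e')=0$, we
get $er_l=0$.

\smallskip
{\it Construction of $g$.} Put $s=\sum_{l,i}d_ir_lt_{l,i}\in J$. Then
$es=0$. By \eqref{eq-under} and the choice of $f$, the element
$r_l^*d_i^*ad_jr_{l'}$ differs from
$\varphi(d_i^*ad_j)r_l^*r_{l'}$ by at most $C\gamma$, where $C$ depends
only on the $d_i$. If $\gamma$ was chosen small enough, then
\eqref{eq-nuc} and \eqref{eq-under} give
$$\|s^*as-ae\|\le2\eta\quad(a\in F),\qquad\|(1-p)s\|\le\eta.$$
Expanding $(a_js-sa_j)^*(a_js-sa_j)$, we find
$\|a_js-sa_j\|^2\le8\eta$ for $j\le j_0$. Thus $c(s)=O(\sqrt\eta)$.
Also $\|s^2\|^2=\|s^*(s^*s-e)s\|\le6\eta$.

Let $T=s-s^*$ and $g=\exp(\pi T/2)$. Then $g-1\in J$ and
$c(g)=O(\sqrt\eta)$. For $h=h_j$ we have $s^*h=s^*eh=0$, so
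$$Th=sh,\qquad\|Tsh+h\|=\|s^2h-(s^*s-e)h\|=O(\sqrt\eta).$$
Thus $z(t)=(\cos t)h+(\sin t)sh$ solves $z'=Tz$ up to $O(\sqrt\eta)$.
As $T$ is skew-adjoint, it follows that $\|gh-sh\|=O(\sqrt\eta)$, and
hence $\|(1-p)gh\|=O(\sqrt\eta)$. If $\eta$ was chosen small enough in
terms of $\eps'$, the unitaries $g_n=\exp(\pi(s_n-s_n^*)/2)$ satisfy
\eqref{eq-move} for large $n$. This contradiction completes Step 3.

\medskip
\noindent{\sc Step 4:} Take an integer $M\ge2/\eps$, put $m=LM$, and
let $\eps'>0$ be small in terms of $L,m,\eps$. Step 3 gives $\delta_0$.
Step 2, applied with $\min(\eps',\delta_0)$, gives $B,x,p$. For this
$p$, Step 3 gives $\delta$, which we take to be at most $\eps'$.

Let $v$ be $(L,\delta)$-small, with $h_1,\dots,h_L$ as in Definition
\ref{def-thin}, and let $g$ satisfy \eqref{eq-move}. The self-adjoint
contractions $k_j=pgh_jg^*p\in\her(p)$ satisfy
$$\|k_j-gh_jg^*\|\le2\eps',\qquad\rho(k_j)\le9\eps'.$$
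Write $y_0=e^{ik_1}\cdots e^{ik_L}$ as a product of $m$ factors of the
form $e^{ik_j/M}$, and obtain $y_i$ by deleting the last $i$ of them.
Then $y_m=1$, $\|y_i-y_{i-1}\|\le1/M$ and $\rho(y_i-1)\le9L\eps'$.
Lemma \ref{lem-spread} gives a unitary $y\in1+B$ with
$$\|gvg^*-[y,x]\|\le(2L+1)\eps'+1/M,\qquad
\rho(y-1)\le m(9L+2m)\eps'.$$
By \eqref{eq-disp}, $\beta(y)$ and $x$ $8\eps'$-commute. Finally
$\rho(v-1)\le(L+3)\eps'$. For $\eps'$ small enough we obtain (a), (b)
and (c). \qed

\subsection{Lifting from the hyperfinite factor}\label{sec-lift}

In this subsection and the next, $A$ has a unique trace $\tau$, and we
regard $A$ as a subalgebra of $\cR$. For $V\in\cR$ put
$c_2(V)=\sum_j2^{-j}\|Va_j-a_jV\|_2$.

\begin{lemma}\label{lem-lift}
For $\eps>0$ there is $\delta>0$ such that for every unitary $V\in\cR$
with $c_2(V)\le\delta$ there is a unitary $v\in A$ with $c(v)\le\eps$
and $\|V-v\|_2\le\eps$.
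\end{lemma}

\begin{proof}
Let $\omega$ be a free ultrafilter. By \cite[Theorem 3.3]{KR2}, the
natural map $A_\omega\cap A'\to\cR^\omega\cap\cR'$ between the norm and
the tracial central sequence algebras is onto. A sequence of
counterexamples would give a unitary in the von Neumann algebra
$\cR^\omega\cap\cR'$. This unitary is the exponential of a skew-adjoint
element, so it lifts to a unitary of $A_\omega\cap A'$, a
contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-onto}:} Let
$\theta\in\Aut(\cR)$. Every automorphism of $\cR$ is approximately
inner (see \cite{C1}), so $\Ad U_n\to\theta$ pointwise in
$\|\cdot\|_2$ for some unitaries $U_n\in\cR$. Apply Section
\ref{sec-cut} to $(U_n)$ and denote the blocks by $Z_i$. Since
$\Ad U_n^*\to\theta^{-1}$, the value of $c_2$ on each of the elements
\eqref{eq-block} tends to zero as $k,l\to\infty$. Using Lemma
\ref{lem-lift}, we can therefore choose inductively the indices $n_i$
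and unitaries $z_i\in A$ so that $\|Z_i-z_i\|_2\le2^{-i}$ and $z_i$
$4^{-i}$-commutes with $a_1,\dots,a_i,z_1,\dots,z_{i-2}$.

By Lemma \ref{lem-prod}, $\alpha'=\Pi(z_1,z_3,\dots)$ and
$\alpha''=\Pi(z_2,z_4,\dots)$ are approximately inner automorphisms of
$A$. The unitaries
$(Z_1Z_3\cdots Z_{2i+1})(z_1z_3\cdots z_{2i+1})^*$ converge in
$\|\cdot\|_2$ to a unitary $T'\in\cR$. In the same way the even blocks
give a unitary $T''$. By \eqref{eq-cut},
$$\theta=\Ad(U_{n_1}T')\circ\alpha'\circ\Ad T''\circ\alpha''.$$
So $\theta$ and $\alpha'\alpha''$ agree in $\Out(\cR)$. \qed

\subsection{Logarithms}\label{sec-log}

The unitary group of $\cZ$ is connected and carries the de la
Harpe--Skandalis determinant. This is the continuous homomorphism
$\Delta\colon U(\cZ)\to\R/\Z$ with $\Delta(e^{ih})=\tau(h)/2\pi$. It is
preserved by unital embeddings $\cZ\to\cZ$. We use the following
special case of Matui's classification of embeddings of commutative
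algebras \cite{M}: {\it two unitaries in $\cZ$ with spectrum $\T$, with
the same spectral measure and the same determinant, are approximately
unitarily equivalent.}

\begin{lemma}\label{lem-log}
Every unitary $w\in\cZ$ with $\Delta(w)=0$ is a norm limit of unitaries
$e^{ih}$ with $h=h^*$, $\|h\|\le2\pi$ and
$\|h\|_2^2\le2\pi^2\|w-1\|_2$.
\end{lemma}

\begin{proof}
We first find a self-adjoint $h$ with $\tau(h)=0$ and with spectrum in
an interval of length $2\pi$, such that $e^{ih}$ is approximately
unitarily equivalent to $w$. If the spectrum of $w$ is not $\T$, use a
continuous branch of the logarithm and subtract a multiple of $2\pi$.
Otherwise the spectral measure $\mu$ of $w$ has full support. Then
there is a continuous non-decreasing $Q\colon\R\to\R$ with
$Q(t+1)=Q(t)+2\pi$, such that $e^{iQ}$ sends Lebesgue measure on any
unit interval to $\mu$. Choose $t_0$ with $\int_{t_0}^{t_0+1}Q=0$, put
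$h=Q(t_0+\zeta)$, and apply Matui's theorem.

Clearly $\|h\|\le2\pi$. Either $h\ge-\pi$ or $h\le\pi$, and by symmetry
we may assume the former. Since $|t|\le\frac\pi2|e^{it}-1|$ on
$[-\pi,0]$,
$$\|h\|_2^2\le2\pi\,\tau(|h|)=4\pi\,\tau(h^-)\le2\pi^2\|w-1\|_2.$$
The unitary conjugates of $h$ are as required.
\end{proof}

The logarithm must also be almost central. This is ensured by the next
lemma; for closely related uses of the flip see \cite{FHRT}.

\begin{lemma}\label{lem-copy}
For $\eps>0$ there is $\delta>0$ with the following property. Every
unitary $v\in\cZ$ with $c(v)\le\delta$ lies within $3\eps$ of a unitary
in some unital subalgebra $D\cong\cZ$ on which $c(z)\le\eps\|z\|$.
\end{lemma}

\begin{proof}
Identify $\cZ$ with $\cZ^{\otimes\infty}$. Choose $\eta>0$ and a finite
subset $F$ of some $B=\cZ^{\otimes k}$ so that $c(z)\le\eps$ for every
contraction $z$ which $4\eta$-commutes with $F$. The flip on
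$B\otimes B$ is approximately inner. So there is a unitary
$s\in B\otimes B$ with $\|s(a\otimes1)s^*-1\otimes a\|\le\eta$ for
$a\in F$.

After an arbitrarily small perturbation, $v$ lies in
$C=\cZ^{\otimes l}$ for some $l\ge k$. Identify $\cZ^{\otimes2l}$ with
$C\otimes C\supset B\otimes B$. Approximating $s$ by a finite sum of
elementary tensors, we see that $v\otimes1$ and $s$ $\eps$-commute if
$\delta$ is small enough, independently of $l$. Now take a unitary
$\sigma\in C\otimes C$ with
$$\|\sigma(v\otimes1)\sigma^*-1\otimes v\|\le\eps,\qquad
\|\sigma(1\otimes a)\sigma^*-a\otimes1\|\le\eta\quad(a\in F).$$
The unitary $t=\sigma s$ $2\eta$-commutes with $F\otimes1$, and
$t^*(1\otimes v)t$ is within $2\eps$ of $v\otimes1$. Put
$D=t^*(1\otimes C)t$.
\end{proof}

\begin{prop}\label{prop-thin}
Let $A$ be $\cZ$ or an AF algebra with a unique trace. An automorphism
of $A$ is thin if and only if it is approximately inner and weakly
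inner.
\end{prop}

\begin{proof}
Necessity was noted after Definition \ref{def-thin}. Conversely, let
$\Ad u_n\to\alpha$ and $\alpha=\Ad U$ with $U\in\cR$. Then
$c_2(u_n^*U)\to0$. By Lemma \ref{lem-lift} there is a central sequence
of unitaries $z_n\in A$ with $\|z_n-u_n^*U\|_2\to0$. Replacing $u_n$ by
$u_nz_n$, we may assume that $\|u_n-U\|_2\to0$. If $A=\cZ$, we also
pass to a subsequence along which $\Delta(u_n)$ converges. For
$v=u_k^*u_l$ and $k,l\to\infty$ we now have $\rho(v-1)\to0$ and, if
$A=\cZ$, also $\Delta(v)\to0$. It suffices to find self-adjoint
elements $h=h_{k,l}$ with
$$\|h\|\le2\pi,\qquad\rho(h)\to0,\qquad\|v-e^{ih}\|\to0,$$
for then $\alpha$ is thin with $L=7$.

If $A=\cZ$, use Lemma \ref{lem-copy} to approximate $v$ by a unitary
$w$ in a copy $D$ of $\cZ$ on whose unit ball $c$ is small. Multiply
$w$ by a scalar close to $1$ so that $\Delta(w)=0$, and apply Lemma
\ref{lem-log} in $D$.

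If $A$ is AF, let $E_1\subset E_2\subset\cdots$ be unital
finite-dimensional subalgebras with dense union. Averaging over the
unitary group of $E_r$ shows that $v$ is asymptotically close to a
unitary $w\in E_r'\cap E_{r'}$, where $r=r(k,l)\to\infty$ slowly and
$r'\ge r$. Write $w=e^{ih}$ with $h\in E_r'\cap E_{r'}$ and
$\|h\|\le\pi$. Then $c(h)\to0$ and
$\|h\|_2\le\frac\pi2\|w-1\|_2\to0$.
\end{proof}

\subsection{End of the proofs}\label{sec-end}

\noindent{\bf Proof of Theorem \ref{thm-least}:} In view of Proposition
\ref{prop-eight}, it remains to show that $K(A)\ne1$. Take $H_n,q_n$
from Lemma \ref{lem-ztower}, with $m=1$ and $\eps=2^{-n}$, in the
$n$-th factor of $\cZ\cong\cZ^{\otimes\infty}$. The automorphism
$\alpha_0=\bigotimes_n\Ad e^{iH_n}$ is weakly inner, and hence thin by
Proposition \ref{prop-thin}. Therefore $\mathrm{id}\otimes\alpha_0$ is
a thin automorphism of $A\otimes\cZ\cong A$. It is outer, since it
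sends the central sequence $(1\otimes q_n)$ to an orthogonal one. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-main}:} All automorphisms of
$A$ are approximately inner, so $K(A)=W(A)$ by Proposition
\ref{prop-thin}. Now (ii) follows from Proposition \ref{prop-eight},
and (iii) from Theorem \ref{thm-onto}. By Theorem \ref{thm-least},
$W(A)$ is non-trivial and lies in every non-trivial normal subgroup.
Since $\Out(\cR)$ is simple \cite{C1}, we get (i). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-af}:} By Elliott's theorem
\cite{E}, the map $\Aut(A)\to\Lambda(A)$ is onto, and its kernel
consists of the approximately inner automorphisms. Together with
Theorem \ref{thm-onto}, this shows that
$\Out(A)\to\Out(\cR)\times\Lambda(A)$ is onto. The kernel of this map
is $K(A)$ by Proposition \ref{prop-thin}, and it is simple by
Proposition \ref{prop-eight}. The list of normal subgroups follows from
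Theorem \ref{thm-least}, because $\Out(\cR)$ is simple and non-abelian.
\qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor-aut}:} The group $U(A)$ is
connected. Its commutator subgroup $U(A)'$ is the kernel of the
determinant $U(A)\to\R/\tau(K_0(A))$, see \cite{HS} for UHF algebras
and \cite{NR} for $\cZ$. Scalars realize all values of the determinant,
so $U(A)=\T\cdot U(A)'$. By \cite{CR}, $U(A)'$ is simple modulo its
center. Hence $\Inn(A)=U(A)/\T$ is simple.

It follows that a normal subgroup of $\Aut(A)$ either contains
$\Inn(A)$ or commutes with it. Suppose that $\alpha$ commutes with
$\Inn(A)$. Then $\alpha(e^{ith})e^{-ith}$ is a scalar for every
self-adjoint $h$ and every $t\in\R$. So $\alpha(h)-h$ is a scalar of
trace zero, and $\alpha=\mathrm{id}$. Thus every non-trivial normal
subgroup contains $\Inn(A)$, and Theorem \ref{thm-main} applies. \qed

\end{document}
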